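\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{font=\normalfont,label=(\roman*)}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H^{d-1}}
\newcommand{\Cr}{\mathcal C}
\newcommand{\en}{\mathbf e}
\newcommand{\ds}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Regularity of cohesive cracks in antiplane shear deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

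\begin{abstract}
We study local minimizers of cohesive fracture energies in antiplane shear, with a free crack path and without activation threshold. The class contains the $\Gamma$-limit of the eigendamage model and the laws of Dugdale and Barenblatt. In every dimension $d$ we show that the set where the opening is at least a given level is essentially closed. Outside a singular set of dimension at most $d-2$, the crack is an embedded hypersurface with a tangent plane. In the plane, for materials of finite strength, each level of the crack lies locally in finitely many arcs of finite total curvature. For power laws the crack is of class $C^{1,\gamma}$ outside a set of dimension strictly less than $d-1$.
\end{abstract}

\maketitle

\section{Introduction}

In the cohesive theories of Dugdale \cite{Dug} and Barenblatt \cite{Bar}, the energy of a crack depends on its opening and vanishes with it; see \cite{BFM} for the variational formulation. If the material has finite strength, lower semicontinuity forces the bulk energy to grow linearly \cite{BBB}, so that cracks compete with diffuse plastic slip. Energies of this kind are the limits of phase field models \cite{CFI,DOT} and, as Auer-Volkmann, Beck and Schmidt have recently shown, of the non-local eigendamage model \cite{ABS}.

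These results produce minimizers in $BV$. The jump set of a $BV$ function is only rectifiable and may be dense, so it remains to be shown that a minimizer describes a crack in the ordinary sense. For Griffith's energy this is the subject of a large theory. The jump set is essentially closed by the theorem of De Giorgi, Carriero and Leaci \cite{DCL} (see \cite{CCI} for linearized elasticity), and it is smooth outside a null set \cite{AFP97,Dav}. Mumford and Shah \cite{MS} conjectured that in the plane it is a locally finite union of arcs. That theory uses two properties: every piece of crack costs a fixed amount per unit area, and the bulk energy is superlinear. A cohesive energy lacks the first, and for finite strength also the second.

Much less is known in the cohesive case. The one-dimensional problem is analyzed in \cite{BDG}. Dal Maso and Garroni \cite{DG} obtained gradient bounds for minimizers. Caffarelli, Cagnetti and Figalli \cite{CCF} proved optimal regularity when the crack is confined to a given hyperplane. We are not aware of any result on the geometry of a minimizing cohesive crack with a free path in dimension $d\ge2$.

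The purpose of this paper is to provide such a theory in the scalar setting. We allow every concave law with a H\"older bound at the origin. We show that the crack of a local minimizer is an embedded hypersurface outside a set of dimension at most $d-2$, which is the dimension of a junction of three cracks. For finite strength in the plane we prove the analogue of the Mumford--Shah conjecture at every level of opening above the plastic range. For power laws we prove $C^{1,\gamma}$ partial regularity.

The proofs rest on three constructions. First, we round the values of the minimizer at a random threshold. By concavity this lowers the mean energy, and De Giorgi's iteration then removes all values between the two lips of a crack. Second, we slide the material on one side into the crack and discard a thin layer. This shows that little plastic slip and few secondary cracks accumulate on a main crack. Third, in the plane, we observe that the energy-momentum tensor has a convex Airy potential whose creases contain the cracks.

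Several ideas are borrowed. The first construction is related to the elimination lemmas for clusters of White \cite{Whi} and Leonardi \cite{Leo}, and to the use of De Giorgi classes for functions of least gradient \cite{HKLS}. The second recalls the translation method of Savar\'e \cite{Sav}. We use the theory of quasiminimal sets \cite{AP,DS}, Federer's dimension reduction \cite{Fed}, Zaj\'\i\v cek's description of the creases of a convex function \cite{Zaj}, and a decay lemma modeled on \cite{DCL}. Finite total curvature also appears in the regularity theory of branched transport \cite{MoSa}.

\subsection*{Outline}
Section~\ref{s:main} states the results, and Section~\ref{s:pre} fixes notation and recalls facts on perimeter. Section~\ref{s:osc} contains the estimates for the oscillation. In Section~\ref{s:blow} we study blow-ups. Section~\ref{s:flat} describes the crack near flat points and completes the proof of the main theorem. The planar case is treated in Section~\ref{s:plane} and power laws in Section~\ref{s:power}.

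\section{Setting of the problem and main results}\label{s:main}

Let $\Omega\subset\R^d$, $d\ge2$, be bounded and open. The cohesive law is a concave, nondecreasing function $\theta\colon[0,\infty)\to[0,\infty)$, not identically zero, such that
\begin{equation}\label{holder}
\theta(t)\le Ct^\alpha\quad\text{for }0\le t\le 1
\end{equation}
with some $\alpha\in(0,1]$. The \emph{strength} and the \emph{plastic range} are
\[
c_0:=\lim_{t\to0}\frac{\theta(t)}t\in(0,\infty],\qquad t_0:=\sup\{t\ge0:\theta(t)=c_0t\},
\]
with the convention $\infty\cdot0=0$. If $c_0<\infty$, then \eqref{holder} holds with $\alpha=1$. For $u\in BV(\Omega)$ and Borel sets $A\subset\Omega$ we put
\[
E(u,A):=\int_A\psi(\nabla u)\dd x+\int_{J_u\cap A}\theta(|[u]|)\dd\HH+c_0|D^cu|(A),
\]
where
\[
\psi(\xi):=\min_{g\in\R^d}\big(|\xi-g|^2+c_0|g|\big).
\]

The $\Gamma$-limit $\tilde E$ of the eigendamage model in \cite[Corollary 2.2]{ABS} has this form. Its law is strictly increasing, and $t_0=\omega_d/\omega_{d-1}$, where $\omega_k$ is the volume of the unit ball of $\R^k$. Further examples are Dugdale's law $\min\{c_0t,G\}$, all laws that are strictly concave near $0$ (for which $t_0=0$), and $\theta(t)=t^\alpha$ with $\alpha<1$ (for which $c_0=\infty$ and $\psi(\xi)=|\xi|^2$).

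We fix $K>0$. A function $u\in BV(\Omega)$ with $\|u\|_\infty\le K$ and finite energy is a \emph{local minimizer} if $E(u,\Omega)\le E(v,\Omega)$ whenever $\{v\neq u\}\Subset\Omega$. Since truncation lowers the energy, it does not matter whether $v$ is required to obey the bound $K$. In particular, Dirichlet problems with data bounded by $K$ have solutions of this kind. We define the \emph{opening} and the \emph{crack} by
\[
o(x):=\lim_{r\to0}\osc_{B_r(x)}u,\qquad \Cr_t:=\{x\in\Omega: o(x)\ge t\},\qquad \Cr:=\{x\in\Omega:o(x)>t_0\},
\]
where $\osc$ is the essential oscillation. Jumps of size at most $t_0$ cost exactly as much as plastic slip and are not counted as cracks.

\begin{theorem}\label{t:main}
Let $u$ be a local minimizer.
\begin{enumerate}
\item We have $o=|[u]|$ on $J_u$. For every $t>0$ the set $\Cr_t$ is closed in $\Omega$, $\HH(\Cr_t)<\infty$, and $\HH(\Cr_t\setminus J_u)=0$.
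\item The set $\Cr\setminus J_u$ has Hausdorff dimension at most $d-2$.
\item For every $x\in\Cr\cap J_u$ and $\eta\in(0,1)$ there is a homeomorphism $\Phi$ of the unit ball $B_1$ onto a neighborhood $U$ of $x$ such that $\Phi$ and $\Phi^{-1}$ are H\"older continuous with exponent $1-\eta$, and
\[
|u-u^\pm(x)|\le\eta\quad\text{a.e.\ in }\Phi\big(B_1\cap\{\pm y_d>0\}\big).
\]
The hypersurface $\Gamma=\Phi(B_1\cap\{y_d=0\})$ contains $x$ and has a tangent plane there.
\end{enumerate}
\end{theorem}

For small $\eta$, part (iii) gives $\Gamma=\{o>2\eta\}\cap U$, and this is all of $\Cr\cap U$ if $t_0>0$. Thus the crack of a minimizer of the eigendamage limit is an embedded hypersurface outside a relatively closed set of dimension at most $d-2$. If $t_0=0$, the theorem shows that $u$ is continuous outside the union of $J_u$ and a set of dimension at most $d-2$.

In the plane we can describe the crack near every point.

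\begin{theorem}\label{t:plane}
Let $d=2$, $c_0<\infty$ and $t>t_0$, and let $u$ be a local minimizer. For every $x\in\Omega$ there are a neighborhood $U$ and arcs $\gamma_1,\dots,\gamma_n$, $n\ge0$, which start at $x$ with pairwise distinct tangents, such that
\[
\Cr_t\cap U\subset\{x\}\cup\gamma_1\cup\dots\cup\gamma_n .
\]
Each arc is the graph of a difference of two convex Lipschitz functions, and so has finite total curvature. If $\theta(t)>\theta(t_0)$, then $\gamma_i\setminus\{x\}\subset\Cr$ for all $i$.
\end{theorem}

For power laws we obtain classical partial regularity.

\begin{theorem}\label{t:power}
Assume that $C^{-1}t^\alpha\le\theta(t)\le Ct^\alpha$ on $[0,1]$ with $\alpha\in(0,1)$, and put $\kappa:=d-1+\frac{\alpha}{2-\alpha}<d$. Let $u$ be a local minimizer.
\begin{enumerate}
\item The set $\overline{J_u}\cap\Omega$ has finite $\mathcal H^\kappa$-measure, and $u$ is harmonic in its complement.
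\item There is a set $\Sigma$ of dimension at most $\kappa-1<d-1$ such that, near every point of $J_u\setminus\Sigma$, the set $\overline{J_u}$ is a hypersurface of class $C^{1,\gamma}$ with $\gamma=\frac{\alpha}{2(2-\alpha)}$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $t_0>0$, the whole jump set can be dense and of infinite measure. Let $u=\frac{c_0}2x_1+\phi(x_1)$ with $\phi$ nondecreasing and $\osc_\Omega u\le t_0$. Every competitor $v$, truncated to the range of $u$, satisfies $E(v,\Omega)\ge c_0D_1v(\Omega)-\frac14c_0^2|\Omega|$. The right-hand side does not depend on $v$, and equality holds for $u$. So $u$ is a local minimizer for any such $\phi$.

If $t_0=0$, we do not know whether $\HH(J_u)$ is locally finite. We also do not claim $C^1$ regularity for finite strength, since a slip surface that ends on the crack should produce a corner. Our arguments use truncations and do not apply to vector-valued displacements.
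\end{remark}

\section{Preliminaries}\label{s:pre}

\paragraph{General notation.}
We write $u_{x,r}(y):=u(x+ry)$ and $1^*:=d/(d-1)$. The perimeter of $F$ in $A$ is $P(F,A)$, and $\partial^*F$ is the reduced boundary. The energy measure $E(u,\cdot)$ is denoted by $\en$. Unless stated otherwise, constants may depend on $d$, $\theta$ and $K$. From now on $u$ is a local minimizer.

\paragraph{Functions of bounded variation.}
We use the notation of \cite{AFP}; $\tilde Du$ is the diffuse part of $Du$, and $S_u$ is the approximate discontinuity set. For $\lambda\in(0,1]$ let $E_\lambda$ be defined as $E$ with $\psi_\lambda(\xi):=\lambda\psi(\xi/\lambda)$ in place of $\psi$. As $\lambda\downarrow0$, the densities $\psi_\lambda$ increase to $\psi_0(\xi):=c_0|\xi|$, which defines $E_0$. The function $u_{x,r}$ is a local minimizer of $E_r$. For $\lambda>0$ the functional $E_\lambda$ is weakly$^*$ lower semicontinuous in $BV$ \cite{BBB}, \cite[Section 5.1]{AFP}.

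Young's inequality gives
\begin{equation}\label{young}
s|\xi|\le\psi_\lambda(\xi)+s^2/4\qquad\text{for all finite }s\in[0,c_0].
\end{equation}
Hence, if all jumps of $v$ in $A$ have size at most $t$,
\begin{equation}\label{coerc}
s|Dv|(A)\le E_\lambda(v,A)+\tfrac14s^2|A|\qquad\text{with }s=\theta(t)/t.
\end{equation}
Since $\theta$ is subadditive, a local minimizer $w$ of $E_\lambda$ satisfies
\begin{equation}\label{comp}
E_\lambda(w,B)\le E_\lambda(v,B)+\int_{\partial B}\theta(|v-w|)\dd\HH
\end{equation}
for every ball $B$ compactly contained in its domain and every $v\in BV(B)$. Taking $v=0$ and using \eqref{coerc}, we get
\begin{equation}\label{upper}
E_\lambda(w,B_\rho)\le C\rho^{d-1},\qquad|Dw|(B_\rho)\le C(\rho^{d-1}+\rho^d).
\end{equation}

\paragraph{Sets of almost minimal perimeter.}
A set $F$ is \emph{$\eta$-minimal} in an open set $B$ if $P(F,B')\le(1+\eta)P(F',B')$ for all balls $B'\Subset B$ and all $F'$ with $F\triangle F'\Subset B'$. It is \emph{$\eta$-flat} in $B_r(y)$ if, for some unit vector $\nu$,
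\[
B_r(y)\cap\{(x-y)\cdot\nu>\eta r\}\subset F\cap B_r(y)\subset\{(x-y)\cdot\nu\ge-\eta r\}.
\]
For (P1)--(P3) below see \cite{AP,DS,Mag}.

\begin{enumerate}[label=(P\arabic*)]
\item If $F$ is $\eta$-minimal with $\eta\le1$, it has an open representative such that $\Gamma=\partial F\cap B$ agrees with $\partial^*F$ up to an $\HH$-null set. In every ball $B_r\subset B$ centered on $\Gamma$, both $F$ and its complement have measure at least $cr^d$, and $cr^{d-1}\le\HH(\Gamma\cap B_r)\le Cr^{d-1}$.
\item If $F_j$ is $\eta_j$-minimal and $\eta_j\to0$, a subsequence converges in $L^1_{\rm loc}$ to a perimeter minimizer. The perimeter measures converge weakly$^*$, and the boundaries converge locally in the Hausdorff sense.
\item Let $P(G,B_1)\le P(G',B_1)+\Lambda|G\triangle G'|$ whenever $G\triangle G'\Subset B_1$, and let $H$ be a half-space whose boundary meets $B_{1/8}$. If $\delta:=\Lambda+|(G\triangle H)\cap B_1|$ is below a dimensional constant, then $\partial G\cap B_{1/2}$ is a graph over $\partial H$ with $C^{1,1/2}$-norm at most $C\delta$. This is De Giorgi's theorem together with interior elliptic estimates.
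\item (Reifenberg's theorem \cite[Theorem 1.1]{DDT}.) For each $\eta'>0$ there is $\eta>0$ with the following property. If $F$ is $\eta$-flat in all small balls centered on $\partial F$ near $x\in\partial F$, then a neighborhood of $x$ is the image of $B_1$ under a homeomorphism which, together with its inverse, is $(1-\eta')$-H\"older, and under which $\{y_d=0\}$ corresponds to $\partial F$.
\end{enumerate}

\section{Estimates for the oscillation}\label{s:osc}

Throughout this section $B_r\Subset\Omega$ is a ball of radius $r\le1$. For a function $w\ge0$ we abbreviate
\[
V(w,\rho):=|\{w>0\}\cap B_\rho|+\HH(\{w>0\}\cap\partial B_\rho).
\]

\begin{lemma}[De Giorgi's iteration]\label{l:dg}
Let $w\in BV(B_r)$ with $0\le w\le2K$, and let $\delta>0$. Suppose that the functions $w_k:=(w-k)_+$ satisfy $|Dw_k|(B_\rho)\le C_*V(w_k,\rho)$ for all $k\in[0,\delta]$ and a.e.\ $\rho<r$. There is $\eps=\eps(d,K,C_*,\delta)>0$ such that $|\{w>0\}\cap B_r|\le\eps r^d$ implies $w\le\delta$ a.e.\ in $B_{r/2}$.
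\end{lemma}

\begin{proof}
Let $k_j=\delta(1-2^{-j})$, $r_j=r(1+2^{-j})/2$ and $m_j=r^{-d}|\{w>k_j\}\cap B_{r_j}|$. Choose $\rho\in(r_{j+1},r_j)$ with $V(w_{k_j},\rho)\le C2^jm_jr^{d-1}$. Sobolev's inequality for $w_{k_j}\chi_{B_\rho}$ gives $2^{-j-1}\delta\,m_{j+1}^{1/1^*}\le C2^jm_j$. Since $1^*>1$, we get $m_j\to0$ if $m_0$ is small.
\end{proof}

The next lemma needs some care because $\theta$ may be constant for large openings. In that case truncation gains nothing on a large jump.

\begin{lemma}[one-sided bound]\label{l:sup}
For every $\delta>0$ there is $\eps>0$ such that, for all $k\in\R$,
\[
|\{u>k\}\cap B_r|\le\eps r^d\quad\Longrightarrow\quad u\le k+\delta\ \text{ a.e.\ in }B_{r/2}.
\]
The same holds for $-u$.
\end{lemma}

\begin{proof}
We may assume $|k|\le K$. By Lemma~\ref{l:dg} it suffices to show that $w:=(u-k)_+$ satisfies $|Dw|(B_\rho)\le CV(w,\rho)$ with $C$ independent of $k$. Since $\theta$ is continuous and $\theta(0)=0$,
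\[
\bar\theta:=\max_{|t|\le K}\fint_{-K}^K\theta(|c-t|)\dd c<\theta(2K).
\]
Choose $t_1$ with $\bar\theta<\theta(t_1)<\theta(2K)$. By concavity, the slope of $\theta$ on $[0,t_1]$ is at least some finite $s\in(0,c_0]$. Let $J^*:=\{x\in J_u:|[u]|>t_1\}$.

First take $v=\min\{u,k\}$ in \eqref{comp}. We have $|[v]|=|[u]|-|[w]|$ on $J_u$. Hence no jump becomes more expensive, and each jump outside $J^*$ saves at least $s|[w]|$. Together with \eqref{young} this gives
\begin{equation}\label{sup1}
s|Dw|(B_\rho\setminus J^*)\le CV(w,\rho).
\end{equation}

Next let $l>k$ be such that $F_l=\{u>l\}$ has finite perimeter. Let $v=c$ on $F_l$ and $v=u$ elsewhere, and average \eqref{comp} over $c\in(-K,K)$. The energy does not increase away from $\partial^*F_l$. On $\partial^*F_l$ the mean cost of $v$ is at most $\bar\theta$. Therefore
\[
(\theta(t_1)-\bar\theta)\,\HH(\partial^*F_l\cap B_\rho\cap J^*)\le\bar\theta\,\HH(\partial^*F_l\cap B_\rho\setminus J^*)+CV(w,\rho).
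\]
We integrate over $l\in(k,K)$. By the coarea formula,
\[
|Dw|(B_\rho\cap J^*)\le C|Dw|(B_\rho\setminus J^*)+CV(w,\rho),
\]
and \eqref{sup1} completes the proof.
\end{proof}

In particular, if $r_j\le1$ and $u_{x_j,r_j}\to U$ in $L^1(B_1)$, then
\begin{equation}\label{usc}
\limsup_{j\to\infty}\ \osc_{B_{r_j/2}(x_j)}u\le\osc_{B_1}U.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:main}\,\textup{(i)}]
The function $o$ is upper semicontinuous, so $\Cr_t$ is closed. At a jump point $o\ge|[u]|$ is obvious, and \eqref{usc} gives the converse.

Let $x\in\Cr_t$, let $r$ be small, and let $M$ and $m$ be the essential supremum and infimum of $u$ on $B_{r/2}(x)$. Then $M-m\ge t$. By Lemma~\ref{l:sup} with $\delta=t/4$, each of the sets $\{u>M-t/3\}$ and $\{u<m+t/3\}$ has measure at least $\eps r^d$ in $B_r(x)$. Hence $x\in S_u$, and $|Du|(B_r(x))\ge c(t)r^{d-1}$ by Poincar\'e's inequality. The first fact gives $\HH(\Cr_t\setminus J_u)=0$, and the second gives $\HH(\Cr_t)\le C(t)|Du|(\Omega)$.
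\end{proof}

\begin{lemma}[gap lemma]\label{l:gap}
For all $a>t_0$ and $\delta>0$ there is $\eps>0$ such that, for all $b\in\R$,
\[
\fint_{B_r}\dist(u,\{b,b+a\})\dd x\le\eps\quad\Longrightarrow\quad\dist(u,\{b,b+a\})\le\delta\ \text{ a.e.\ in }B_{r/4}.
\]
\end{lemma}

\begin{proof}
We take $b=0$ to simplify the notation. Since $a>t_0$, the function $\theta$ is not linear on $[0,a]$, so $\theta(a/2)>\theta(a)/2$. By continuity, after decreasing $\delta$, there is $\gamma>0$ with
\begin{equation}\label{gamma}
\theta(h+\ell/2)-\tfrac12\theta(h)-\tfrac12\theta(h+\ell)\ge\gamma\qquad\text{for }0\le h\le2\delta,\quad a-2\delta\le\ell\le a.
\end{equation}
By Lemma~\ref{l:sup} we may assume $-\delta\le u\le a+\delta$ in $B_{r/2}$. For $k\in[0,\delta/2]$ put
\[
I=(a_1,a_2):=\Big(\frac\delta2+k,\ a-\frac\delta2-k\Big),\qquad\ell:=|I|,\qquad w:=\dist(u,\R\setminus I).
\]
We claim that $|Dw|(B_\rho)\le CV(w,\rho)$ for a.e.\ $\rho<r/2$, with $C$ independent of $k$. The lemma then follows from Lemma~\ref{l:dg}, applied in $B_{r/2}$ to the function $w$ with $k=0$.

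For $s\in I$ let $\pi_s$ be the identity outside $I$, equal to $a_1$ on $(a_1,s]$, and equal to $a_2$ on $(s,a_2)$. For a.e.\ $s$ we have $v_s:=\pi_s(u)\in BV$. We compute the mean over $s\in I$ of the energy saved when $u$ is replaced by $v_s$.

\emph{Outside $J_u$}, the diffuse energy on $\{u\in I\}$ disappears, and jumps of size $\ell$ appear on $\partial^*\{u>s\}$. By the coarea formula their mean cost is $\theta(\ell)\ell^{-1}|\tilde Dw|(B_\rho)$. We apply \eqref{young} with the slope $2\theta(\ell/2)/\ell\le c_0$, and \eqref{gamma} with $h=0$. This shows that the mean saving is at least
\[
\frac{2\gamma}\ell|\tilde Dw|(B_\rho)-C|\{w>0\}\cap B_\rho|.
\]

\emph{On $J_u$}, let $s_1<s_2$ be the traces. If neither lies in $I$, nothing changes and $[w]=0$. If $s_1\le a_1<s_2<a_2$, put $h=a_1-s_1\le2\delta$ and $t=s_2-a_1$. The mean saving is
\[
\theta(h+t)-\Big(1-\frac t\ell\Big)\theta(h)-\frac t\ell\,\theta(h+\ell).
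\]
This is a concave function of $t\in[0,\ell]$ which vanishes at the endpoints and is at least $\gamma$ at $\ell/2$. So it is at least $\frac{2\gamma}\ell\min\{t,\ell-t\}=\frac{2\gamma}\ell|[w]|$. The case $a_1<s_1<a_2\le s_2$ is symmetric. If both traces lie in $I$, the mean saving is the same expression with $h=0$ and $t=s_2-s_1$, and again $|[w]|\le\min\{t,\ell-t\}$.

The boundary term in \eqref{comp} is at most $\theta(a)\HH(\{w>0\}\cap\partial B_\rho)$. Averaging \eqref{comp} over $s$ proves the claim.
\end{proof}

\section{Compactness and blow-up}\label{s:blow}

Let $\mathscr M$ be the set of local minimizers of $E_0$ in $BV_{\rm loc}(\R^d)$ which are bounded by $K$.

\begin{lemma}[compactness]\label{l:cpt}
Let $\lambda_j\to0$, $\lambda_j\ge0$. Let $u_j$ be local minimizers of $E_{\lambda_j}$, bounded by $K$, on domains that exhaust $\R^d$. Then a subsequence converges in $L^1_{\rm loc}$ to some $U\in\mathscr M$, and the energy measures converge weakly$^*$.
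\end{lemma}

\begin{proof}
By \eqref{upper} a subsequence converges to some $U$. For $\lambda>0$ and bounded open $A$ we have $E_\lambda(U,A)\le\liminf_jE_{\lambda_j}(u_j,A)$. By monotone convergence the same holds for $\lambda=0$. Along a further subsequence, $\int_{\partial B_\rho}\theta(|u_j-U|)\dd\HH\to0$ for a.e.\ $\rho$. If $\{v\ne U\}\Subset B_\rho$, then \eqref{comp} and $E_{\lambda_j}\le E_0$ give
\[
\limsup_{j\to\infty}E_{\lambda_j}(u_j,B_\rho)\le E_0(v,B_\rho).
\]
So $U\in\mathscr M$. The choice $v=U$ gives the convergence of the energy measures.
\end{proof}

Let $U\in\mathscr M$, with energy measure $\en_U$ and $\nu:=\mathrm dDU/\mathrm d|DU|$. For a diffeomorphism $\Psi$, the energy of $U\circ\Psi^{-1}$ is $\int|(\cof\nabla\Psi)\nu|\dd\en_U$. Hence $\en_U$, with the planes $\nu^\perp$, is a stationary varifold. The monotonicity formula \cite{Sim} gives
\begin{equation}\label{mono}
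R^{1-d}\en_U(B_R)-r^{1-d}\en_U(B_r)=\int_{B_R\setminus B_r}\frac{(\nu\cdot x)^2}{|x|^{d+1}}\dd\en_U .
\end{equation}
If $r^{1-d}\en_U(B_r)$ is constant, then $x\cdot DU=0$, which means that $U$ is $0$-homogeneous. By Lemma~\ref{l:cpt} this applies to every blow-up of an element of $\mathscr M$.

Let $\mathscr P$ be the set of functions $b+a\chi_H$ with values in $[-K,K]$, where $a\ge0$ and $H$ is a half-space with $0\in\partial H$. We call $x\in\Omega$ a \emph{flat point} if $u_{x,r_j}$ converges in $L^1(B_1)$ to an element of $\mathscr P$ for some $r_j\to0$. In this case $a=o(x)$ by \eqref{usc}. Every jump point is flat.

\begin{proposition}\label{p:fed}
The set of points which are not flat has dimension at most $d-2$.
\end{proposition}

\begin{proof}
The set $\mathscr P$ is compact in $L^1(B_1)$. So every point which is not flat belongs, for some rational $\eps,r_0>0$, to the relatively closed set
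\[
Z:=\{x:\dist(x,\partial\Omega)>r_0,\ \dist_{L^1(B_1)}(u_{x,r},\mathscr P)\ge\eps\text{ for all }r\le r_0\}.
\]
For $U\in\mathscr M$ define $Z(U)$ by the same inequality, required for all $r>0$. These conditions pass to limits of functions and points.

Suppose that $\mathcal H^s(Z)>0$ for some $s>d-2$. At $\mathcal H^s$-a.e.\ point, $Z$ has positive upper density with respect to the content $\mathcal H^s_\infty$. We blow up at such a point and use the upper semicontinuity of the content, as in \cite{Fed}. This gives $U\in\mathscr M$ with $\mathcal H^s(Z(U))>0$. After a second such blow-up, $U$ is $0$-homogeneous.

Assume that $U$ is invariant under a subspace $W$ with $\dim W\le d-2$. Since $\mathcal H^s(W)=0$, we can blow up at a density point $y\notin W$. The limit is again homogeneous, and its set $Z(\cdot)$ has positive measure. It is invariant under $W+\R y$, because $x\cdot DU=0$. After finitely many steps we reach a homogeneous function of one variable, that is, $U\in\mathscr P$. But then $Z(U)=\emptyset$, a contradiction.
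\end{proof}

\section{The crack near a flat point}\label{s:flat}

\subsection{Flatness at all scales}

\begin{proposition}\label{p:flat}
Let $a>t_0$ and $0<\eta<\min\{1,a/8\}$. There is $\eps>0$ with the following property. Suppose that $B_r(x)\Subset\Omega$, $r\le1$, and
\[
\|u_{x,r}-b-a\chi_H\|_{L^1(B_1)}\le\eps\quad\text{for some }b+a\chi_H\in\mathscr P.
\]
Put $B:=B_{r/8}(x)$, $F:=\{u>b+a/2\}$ and $\Gamma:=\partial F\cap B$. Then:
\begin{enumerate}
\item $|u-b-a\chi_F|\le\eta$ a.e.\ in $B$. Thus $o\ge a-2\eta$ on $\Gamma$ and $o\le2\eta$ on $B\setminus\Gamma$.
\item $F$ is $\eta$-minimal in $B$. It is $\eta$-flat in $B$, with the normal of $H$, and in every ball $B_\rho(y)\subset B$ with $y\in\Gamma$.
\item $\HH(\partial^*A\cap\Gamma)\le2P(A,F)$ for every set $A\subset F$ of finite perimeter with $A\Subset B$. The same holds with $B\setminus\overline F$ in place of $F$.
\end{enumerate}
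\end{proposition}

\begin{proof}
Let $\delta\le\eta$ be small. By Lemma~\ref{l:gap} we may assume $|u-b-a\chi_F|\le\delta$ in $B_{r/4}(x)$. In particular, $F$ has finite perimeter there.

Given $F\triangle F'\Subset B'\Subset B_{r/4}(x)$, let $v=b+a$ on $F'\setminus F$, $v=b$ on $F\setminus F'$, and $v=u$ elsewhere. The energy does not increase outside $\partial^*F\cup\partial^*F'$. The jumps of $v$ are at most $a+2\delta$ on $\partial^*F'$ and at most $2\delta$ on $\partial^*F\setminus\partial^*F'$. Hence
\[
\big(\theta(a-2\delta)-\theta(2\delta)\big)P(F,B')\le\theta(a+2\delta)P(F',B').
\]
So $F$ is $\eta'$-minimal, with $\eta'\to0$ as $\delta\to0$, and (i) follows with the representative from (P1). If $F'=F\setminus A$, the jumps on $\partial^*F\cap\partial^*F'$ do not change, and the same comparison gives (iii).

It remains to prove flatness, and we may assume that $\eta$ is small. By (P3) there is a dimensional $\tau\in(0,1/2)$ such that a perimeter minimizer which is $\eta$-flat in $B_1$, with $0$ on its boundary, is $\eta/2$-flat in $B_\rho$ for all $\rho\le\tau$. By (P2) and a compactness argument, the following holds if $\eta'$ is small enough: whenever $F$ is $\eta$-flat in $B_\rho(y)$ with $y\in\Gamma$, it is $\eta$-flat in $B_{\rho'}(y)$ for all $\rho'\in[\tau^2\rho,\tau\rho]$. For small $\eps$, (P1) shows that $F$ is $\eta$-flat in $B$, and in $B_\rho(y)$ for all $y\in\Gamma$ and $\rho\in[\tau r/8,r/8]$. Induction gives (ii).
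\end{proof}

For the rest of this section we fix a flat point $x_0\in\Cr$, and we put $a=o(x_0)$. For every small $\eta>0$ there is a ball $B$ centered at $x_0$ in which (i)--(iii) hold. We call it an \emph{$\eta$-ball}. The set $F$ does not depend on $\eta$, and $x_0\in\Gamma$. We write
\begin{equation}\label{mu}
\ds(x):=\dist(x,\Gamma),\qquad\mu(A):=\en(A\cap B\setminus\Gamma).
\end{equation}
All statements about $F$ also hold for the other side $B\setminus\overline F$.

\begin{lemma}\label{l:poinc}
There are dimensional constants $\eta_d$ and $C$ such that the following holds in every $\eta$-ball with $\eta\le\eta_d$, for all bounded $\varphi\in BV(F\cap B)$.
\begin{enumerate}
\item If $\varphi$ vanishes near $\partial B$, then $\|\varphi\|_{L^{1^*}(F)}+\int_\Gamma|\varphi|\dd\HH\le C|D\varphi|(F)$.
\item Let $y\in\Gamma$ and $B_r(y)\subset B$. Let $c$ be a median of $\varphi$ on the cap $D=B_r(y)\cap\{(x-y)\cdot\nu>\eta_dr\}\subset F$. Then
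\[
\int_{F\cap B_{r/2}(y)}|\varphi-c|\dd x\le Cr|D\varphi|(F\cap B_r(y)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\HH(\Gamma)<\infty$, almost all level sets $\{|\varphi|>l\}$ have finite perimeter in $\R^d$. Part (i) follows from Proposition~\ref{p:flat}\,(iii), the coarea formula and Sobolev's inequality.

For (ii), let $A\subset F$ satisfy $|A\cap D|\le|D|/2$, and put $P=P(A,F\cap B_r(y))$ and $m(\rho)=|A\cap B_\rho(y)|$. By the coarea formula it suffices to show $m(r/2)\le CrP$. This is clear if $P\ge\eta_dr^{d-1}$. Otherwise, the relative isoperimetric inequality in $D$ and flatness give $m(r)\le C\eta_dr^d$. By (i), $m^{1/1^*}\le C_1(P+m')$ a.e.\ in $(0,r)$. If $m(r/2)^{1/1^*}>2C_1P$, then $m^{1/1^*}\le2C_1m'$ on $(r/2,r)$. This forces $m(r)\ge cr^d$, which is impossible for small $\eta_d$. Hence $m(r/2)\le Cr\,m(r/2)^{1/1^*}\le CrP$.
\end{proof}

\subsection{Estimate of the energy near the crack}

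The general bound \eqref{upper} allows the energy $\mu$ to concentrate near $\Gamma$. We now show that it is almost proportional to the width of a layer around $\Gamma$.

\begin{proposition}\label{p:slab}
For every $p\in(0,1)$ there are $R,C'>0$ such that
\[
(\mu+|Du|)\big(\{x\in B_R(x_0):0<\ds(x)<s\}\big)\le C's^p\qquad\text{for all }s>0.
\]
\end{proposition}

\begin{proof}
By \eqref{coerc} and (P1) it suffices to estimate $\mu$, and by symmetry only on $F$. We choose $\eps>0$ small depending on $a$, and then $\eta\le\eps$ small depending on $a$, $\eps$ and $p$. Let $B_{40R}(x_0)$ be contained in an $\eta$-ball. In this proof $C$ is dimensional, while $C'$ may depend on everything except $s$ and $s_0$. Put
\[
\zeta(x):=\min\{1,(2-|x-x_0|/R)_+\},\qquad q:=\ds/\zeta,\qquad m(s):=\mu(F\cap\{q<s\}),
\]
with $q=\infty$ where $\zeta=0$.

\emph{Step 1: A map that pushes $F$ into itself.}
Let $\varphi_t$ be a radial mollifier which is positive on $B_t$ and vanishes elsewhere. For $x\in B_{2R}(x_0)$ and $2\ds(x)\le t\le12R$, define
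\[
N(x,t):=\frac{\nabla(\chi_F*\varphi_t)(x)}{|\nabla(\chi_F*\varphi_t)(x)|}.
\]
Let $y\in\Gamma$ be nearest to $x$, and let $\nu$ be the direction of flatness in $B_{2t}(y)$. For the corresponding half-space, the numerator is a multiple of $\nu$ of length at least $c/t$. The set $F$ differs from this half-space by measure at most $C\eta t^d$ in $B_{2t}(y)$. Hence
\begin{equation}\label{N}
|N-\nu|+t|\nabla_{x,t}N|\le C\eta .
\end{equation}
For $0<s\le\eta R$ and $z\in B_1$ define
\[
\Psi(x)=\Psi_{s,z}(x):=x+s\zeta(x)\big(N(x,t(x))+\eps z\big),\qquad t(x):=4(\ds(x)+s\zeta(x)),
\]
and let $\Psi(x)=x$ where $\zeta=0$. By \eqref{N},
\begin{equation}\label{DPsi}
|\nabla\Psi-I|\le C\Big(\frac sR+\eta\frac s{s+q}\Big)\le C\eta .
\end{equation}
So $\Psi$ is a bi-Lipschitz map of $B_{2R}(x_0)$ onto itself.

Let $x\in\overline F$ with $\zeta(x)>0$, and let $t=t(x)$. By flatness, $\ds$ and the height $(\,\cdot-y)\cdot\nu$ differ by at most $C\eta t$ on $\overline F\cap B_t(y)$. The map $\Psi$ raises the height of $x$ by $s\zeta(x)(1+O(\eps))$. Moreover $\zeta(\Psi(x))=\zeta(x)(1+O(\eta))$. Therefore
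\begin{equation}\label{push}
\Psi(x)\in F,\qquad q(\Psi(x))=(1+O(\eps))\,(q(x)+s).
\end{equation}

\emph{Step 2: The change of the trace.}
Let $u^+$ be the trace of $u$ on $\Gamma$ from $F$. We claim that
\begin{equation}\label{trace}
\fint_{B_1}\int_\Gamma|u\circ\Psi_{s,z}-u^+|\dd\HH\dd z\le(1+C\eps)\,|Du|\big(F\cap\{q<(1+C\eps)s\}\big).
\end{equation}
Here $u\circ\Psi_{s,z}$ is evaluated at Lebesgue points of $u$. By Fubini's theorem, for a.e.\ $z$ this is possible $\HH$-a.e.\ on $\Gamma\cap\{\zeta>0\}$, and it gives the trace of $u\circ\Psi_{s,z}$ from $F$. Points with $\zeta=0$ do not contribute.

For $x\in\Gamma$ consider the curves $\sigma\mapsto x+\sigma(N(x,4\sigma)+\eps z)$, $0<\sigma\le s\zeta(x)$. Their speed is at most $1+C\eps$. As $z$ varies, they fill the balls
\[
B^{x,\sigma}:=\overline B_{\eps\sigma}\big(x+\sigma N(x,4\sigma)\big)\subset F.
\]
For $\HH$-a.e.\ $x$, the mean of $|u-u^+(x)|$ over $B^{x,\sigma}$ tends to $0$ with $\sigma$. We integrate along the curves, first for mollifications of $u$. The left-hand side of \eqref{trace} is then at most $(1+C\eps)\int\varrho\dd|Du|$, where
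\[
\varrho(y):=\int_\Gamma\int_0^{s\zeta(x)}\frac{\chi_{B^{x,\sigma}}(y)}{|B^{x,\sigma}|}\dd\sigma\dd\HH(x).
\]
By \eqref{push}, $\varrho$ vanishes outside $F\cap\{q<(1+C\eps)s\}$. Only pairs with $\sigma=(1+O(\eps))\ds(y)$ and $|x-y|\le2\ds(y)$ contribute to $\varrho(y)$.

Rescale by $\ds(y)$. If $\Gamma$ were a hyperplane with normal $N\equiv\nu$, a change of variables would give
\[
\varrho(y)\le\fint_{B_1}(1+\eps z\cdot\nu)^{-1}\dd z\le1+C\eps.
\]
As $\eta\to0$, the rescaled measures $\HH\llcorner\Gamma$ converge weakly$^*$ to that of a hyperplane by (P2), and $N$ converges uniformly to its normal by \eqref{N}. So $\varrho\le1+C\eps$, with a larger $C$, once $\eta$ is small in terms of $\eps$. This proves \eqref{trace}.

\emph{Step 3: Comparison.}
Let $v=u\circ\Psi$ on $F$ and $v=u$ elsewhere. By \eqref{push}, $\Psi(F)$ does not meet $\{q<(1-C\eps)s\}$. The function $\psi$ is radial and satisfies $\psi(l\xi)\le l^2\psi(\xi)$ for $l\ge1$. Hence a bi-Lipschitz change of variables with local constant $1+\omega$ increases each of the three parts of the energy by a factor at most $1+C\omega$. The jumps of $u$ and $v$ on $\Gamma$ are at least $a-2\eta$. On $[a-2\eta,\infty)$ the slope of $\theta$ is at most $L:=\theta(a-2\eta)/(a-2\eta)$. Minimality and \eqref{DPsi} give
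\[
m((1-C\eps)s)\le C's+C\eta\int_F\frac s{s+q}\dd\mu+L\int_\Gamma|u\circ\Psi-u^+|\dd\HH .
\]

We average over $z$ and insert \eqref{trace}. The jumps of $u$ in $F$ are at most $2\eta$, so \eqref{coerc} applies with the slope $M:=\theta(2\eta)/(2\eta)$. As $\eta\to0$, the quotient $L/M$ tends to $\theta(a)/(c_0a)$, which is less than $1$ because $a>t_0$. Thus $L/M\le1-c$ with $c=c(a)>0$. By (P1) we also have $|\{q<2s\}|\le C's$. Therefore
\begin{equation}\label{rec}
m((1-C\eps)s)\le(1-c)(1+C\eps)\,m((1+C\eps)s)+C\eta\int_F\frac s{s+q}\dd\mu+C's .
\end{equation}

\emph{Step 4: Conclusion.}
For $s_0>0$ let $Q:=\sup_{s\ge s_0}s^{-p}m(s)<\infty$. For $s\ge s_0$,
\[
\int_F\frac s{s+q}\dd\mu\le m(s)+s\int_s^\infty\frac{m(t)}{t^2}\dd t\le\frac{2}{1-p}\,Qs^p .
\]
We use \eqref{rec} for $s\le\eta R$, and the boundedness of $m$ for larger $s$. If $\eps$ and then $\eta$ are small enough, we obtain $Q\le(1-c/2)Q+C'$. So $Q$ is bounded independently of $s_0$. Since $q=\ds$ on $B_R(x_0)$, the proposition follows.
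\end{proof}

\subsection{Conclusion and proof of Theorem~\ref{t:main}}

For $y\in\Gamma$ we measure the deviation from minimality by
\[
\dev(y,r):=r^{1-d}\sup\big\{P(F,B_r(y))-P(F',B_r(y)):F'\triangle F\Subset B_r(y)\big\}.
\]

\begin{lemma}\label{l:dev}
In an $\eta$-ball with $\eta$ small, let $y\in\Gamma$ and $\gamma\in(0,1)$. Suppose that
\[
|Du|(B_r(y)\setminus\Gamma)\le C_*r^{d-1+\gamma}\quad\text{for }r\le r_1.
\]
Then $\dev(y,r)\le Cr^{\alpha\gamma}$ for $r\le r_1/8$, with $C$ depending on $C_*$ and $a$. Moreover, the blow-up of $F$ at $y$ is a half-space, and $y\in J_u$.
\end{lemma}

\begin{proof}
Let $c^\pm$ be the medians of $u$ on the two caps of $B_{8r}(y)$. By both parts of Lemma~\ref{l:poinc} there is $\rho\in(r,2r)$ such that
\[
\int_{\Gamma\cap B_\rho(y)}\big(|u^+-c^+|+|u^--c^-|\big)\dd\HH+\int_{\partial B_\rho(y)}|u-c^+\chi_F-c^-\chi_{F^c}|\dd\HH\le Cr^{d-1+\gamma}.
\]
Take $v=c^+$ on $F'$ and $v=c^-$ off $F'$ in \eqref{comp}. By subadditivity, Jensen's inequality and \eqref{holder},
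\[
\theta(c^+-c^-)\big(P(F,B_\rho(y))-P(F',B_\rho(y))\big)\le Cr^{d-1}\theta(Cr^\gamma)\le Cr^{d-1+\alpha\gamma}.
\]
Since $c^+-c^-\ge a/2$, this is the bound on $\dev$.

Let $\phi(r)$ be the minimum of $r^{-d}|(F\triangle H)\cap B_r(y)|$ over all half-spaces $H$. By flatness, $\phi(r)\le C\eta$. Rescale $B_r(y)$ to $B_1$ and put $\Lambda=\dev(y,r)^{1/2}$. Let $G$ minimize $P(G,B_1)+\Lambda|G\triangle F|$ among sets that agree with $F$ outside $\overline B_{1/2}$; if $\Lambda=0$, take $G=F$. Then $|G\triangle F|\le\Lambda$, and (P3) applies to $G$ in $B_{1/2}$. For a suitable dimensional $\tau$ we get
\[
\phi(\tau r)\le C\tau^{1/2}(\phi(r)+\Lambda)+\tau^{-d}\Lambda\le\tfrac12\phi(r)+Cr^{\alpha\gamma/2}.
\]
Hence $\phi(r)$ decays like a positive power of $r$. The normals of the optimal half-spaces therefore converge, and by (P1) the blow-up of $F$ at $y$ is a half-space.

Finally, by Lemma~\ref{l:poinc}\,(ii), the medians at radii $r$ and $r/2$ differ by at most $Cr^\gamma$ on each side. So they converge, and their limits are one-sided approximate limits of $u$. These differ by at least $a/2$, so $y\in J_u$.
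\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}\,\textup{(ii)} and \textup{(iii)}]
Part (iii) follows from Proposition~\ref{p:flat} and (P4). The images of the two half-balls are connected and avoid $\Gamma$, so they lie in $F$ and in its complement, respectively. The tangent plane at $x\in J_u$ exists by (P1).

For (ii), fix $t>t_0$ and $p,\gamma\in(0,1)$. Let $x_0\in\Cr_t$ be flat, and choose $R$ as in Proposition~\ref{p:slab}, so small that $\Cr_t\cap B_R(x_0)\subset\Gamma$. By Lemma~\ref{l:dev}, each $y\in\Gamma\cap B_{R/2}(x_0)\setminus J_u$ satisfies
\[
|Du|(B_r(y)\setminus\Gamma)>r^{d-1+\gamma}
\]
for infinitely many dyadic $r$. By Proposition~\ref{p:slab}, a disjoint family of such balls of radius $r$ has at most $C'r^{-(d-1+\gamma-p)}$ members. Hence these points form a set of dimension at most $d-1+\gamma-p$. Countably many balls $B_{R/2}(x_0)$ cover the flat points of $\Cr_t$. We let $p\to1$, $\gamma\to0$ and $t\to t_0$, and conclude with Proposition~\ref{p:fed}.
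\end{proof}

\section{The planar case}\label{s:plane}

In this section $d=2$ and $c_0<\infty$.

\begin{lemma}[Airy potential]\label{l:airy}
On every disc contained in $\Omega$ there is a convex function $A$ such that $\Delta A=\en+g\mathcal L^2$ with $g\in L^\infty$.
\end{lemma}

\begin{proof}
Let $\en^s$ be the singular part of $\en$, and let $\nu=\mathrm dDu/\mathrm d|Du|$. The function $\psi$ is of class $C^1$ with bounded gradient. Inner variations therefore show that the measure
\[
T:=\Big(\psi(\nabla u)I-\nabla u\otimes D\psi(\nabla u)+\frac{c_0^2}4I\Big)\mathcal L^2+(I-\nu\otimes\nu)\,\en^s
\]
is divergence free. The vector $D\psi(\xi)$ is parallel to $\xi$, and
\[
\psi(\xi)-\xi\cdot D\psi(\xi)=-\tfrac14|D\psi(\xi)|^2\in[-c_0^2/4,0].
\]
So $T$ is symmetric and positive semidefinite, and $\operatorname{tr}T-\en$ is a bounded function. On a disc, a symmetric divergence-free tensor has the form $\cof D^2A$. Since $T\ge0$, the potential $A$ is convex.
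\end{proof}

Fix a point $x$ of such a disc, and let $P=\partial A(x)$ be the subdifferential. For a unit vector $\tau$, let $P_\tau$ be the face of $P$ with outer normal $\tau$, and let $|P_\tau|$ be its length. As $r\to0$, the functions $(A(x+r\,\cdot)-A(x))/r$ converge locally uniformly to the support function $h_P$ of $P$. By Lemmas~\ref{l:cpt} and~\ref{l:airy}, every blow-up $U$ of $u$ at $x$ has energy measure $\Delta h_P$. Since $h_P$ is $1$-homogeneous, \eqref{mono} shows that $U$ is $0$-homogeneous. Let $a(\tau)\ge0$ be the size of the jump of $U$ across the ray with direction $\tau$. Comparing the two measures on this ray, we find
\begin{equation}\label{face}
\theta(a(\tau))=|P_\tau| .
\end{equation}
In particular,
\begin{equation}\label{diam}
\diam\partial A(y)\ge\theta(|[u](y)|)\qquad\text{for all }y\in J_u .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:plane}]
\emph{Step 1: Subdifferentials along the crack.}
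Let $t'>t_0$, and let $y_j\in\Cr_{t'}\setminus\{x\}$ satisfy $y_j\to x$ and $(y_j-x)/r_j\to\tau$, where $r_j=|y_j-x|$. We claim that
\begin{equation}\label{conv}
|P_\tau|\ge\theta(t'),\qquad\partial A(y_j)\to P_\tau\ \text{ in the Hausdorff distance}.
\end{equation}
It suffices to prove this along a subsequence for which $u_{x,r_j}\to U$. Put $a=a(\tau)$. The blow-up of $U$ at $\tau$ is an element of $\mathscr P$ with jump $a$. If $\rho_j\to0$ slowly enough, then $u_{y_j,\rho_jr_j}$ converges to the same function. By \eqref{usc} we have $a\ge t'$, and \eqref{face} gives the first claim.

Given $\eta>0$, Proposition~\ref{p:flat} applies in $B_{\rho_jr_j}(y_j)$ for large $j$. It shows that $y_j$ lies on a curve $\Gamma$ on which $o\ge a-2\eta$. Jump points are dense in $\Gamma$, and $\partial A$ is upper semicontinuous. So \eqref{diam} gives $\diam\partial A(y_j)\ge\theta(a-2\eta)$. Hence
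\[
\liminf_{j\to\infty}\diam\partial A(y_j)\ge\theta(a)=|P_\tau|.
\]
On the other hand, $(\xi_j-\xi)\cdot(y_j-x)\ge0$ for $\xi_j\in\partial A(y_j)$ and $\xi\in P$. So every limit point of $\xi_j$ lies in the segment $P_\tau$. Since the sets $\partial A(y_j)$ are convex, \eqref{conv} follows.

\emph{Step 2: Construction of the arcs.}
The set $P$ has only finitely many faces of length at least $\theta(t)$. By Step~1, $\Cr_t$ approaches $x$ along only finitely many directions $\tau_1,\dots,\tau_n$. Fix one of them, and choose coordinates with $x=0$ and $\tau_i=e_1$. Let $[p_1,p_2]$ be the middle third of the projection of $P_{\tau_i}$ onto the second axis. For a small fixed $R$ put
\[
g_k(s):=\min_{|z|\le R}\big(A(s,z)-p_kz\big)\quad(k=1,2),\qquad h:=\frac{g_1-g_2}{p_2-p_1}.
\]
The functions $g_1$ and $g_2$ are convex and Lipschitz.

Let $y=(s,z)\in\Cr_t$ be close to $0$, with direction close to $\tau_i$. By \eqref{conv}, the projection of $\partial A(y)$ contains $p_1$ and $p_2$. So $z$ attains both minima, and $z=h(s)$. Such points accumulate at $0$ with direction $e_1$, and $h$ has one-sided derivatives. Hence $h(0)=0$ and $h'(0+)=0$. We let $\gamma_i$ be the graph of $h$ over a short interval $[0,s_0]$. These arcs cover $\Cr_t\setminus\{x\}$ near $x$.

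\emph{Step 3: The arcs lie in the crack.}
Let $\theta(t)>\theta(t_0)$, and let $s_j\downarrow0$. Along a subsequence, $u_{0,s_j}\to U$. By \eqref{face} and \eqref{conv}, the jump $a$ of $U$ in the direction $e_1$ satisfies $\theta(a)\ge\theta(t)$, so $a>t_0$. For $\rho_j\to0$ slowly, Proposition~\ref{p:flat} applies in $B_{\rho_js_j}(s_je_1)$. It shows that the vertical diameter of this ball contains a point $y_j\in\Cr_{t'}$, where $t'=(a+t_0)/2$. By \eqref{conv} and the argument of Step~2, $y_j=(s_j,h(s_j))$ for large $j$. Since the sequence $s_j$ was arbitrary, $(s,h(s))\in\Cr$ for all small $s>0$.
\end{proof}

\section{Power laws}\label{s:power}

We now work under the assumptions of Theorem~\ref{t:power}. Then $t_0=0$, $\psi(\xi)=|\xi|^2$ and $D^cu=0$, and $\theta(t)$ is comparable to $t^\alpha$ on $[0,2K]$. We put $\beta:=1/(2-\alpha)$, so that
\[
\kappa=d-2+2\beta=d-1+\alpha\beta.
\]
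We fix $\kappa'\in(\kappa,d)$ and treat two cases together:
\begin{enumerate}[label=(\alph*)]
\item $\mu=\en$, and $B_\rho(y)\Subset\Omega$ is arbitrary;
\item $x_0\in J_u$ is fixed, $\mu$ is given by \eqref{mu}, and $y\in\Gamma$ with $|y-x_0|\le\rho_0$.
\end{enumerate}

\begin{lemma}[decay]\label{l:decay}
In both cases there are $\tau,\eps_0,\rho_0\in(0,1)$ such that, for $\rho\le\rho_0$,
\[
\mu(B_\rho(y))\le\eps_0\rho^\kappa\quad\Longrightarrow\quad\mu(B_{\tau\rho}(y))\le\tau^{\kappa'}\max\{\mu(B_\rho(y)),\rho^{\kappa'}\}.
\]
\end{lemma}

\begin{proof}
We give the proof in case (b). In case (a) the set $F$ is the whole ball, Lemma~\ref{l:poinc} is classical, and all terms on $\Gamma$ are absent. Fix a small $\tau<1/16$. Suppose that the claim fails for balls $B_{\rho_j}(y_j)$ with $\rho_j\to0$, $y_j\to x_0$, and $\mu(B_{\rho_j}(y_j))=\eps_j\rho_j^\kappa$, where $\eps_j\to0$. These balls lie in $\eta_j$-balls with $\eta_j\to0$.

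\emph{Step 1: Normalization.}
Rescale the balls to $B_1$, and rotate them so that the rescaled sets $F_j$ converge to a fixed half-space $H$. Put
\[
\lambda_j:=\eps_j^{1/2}\rho_j^\beta,\qquad T_j:=\eps_j^{-1/2},\qquad M_j:=T_j^{2-\alpha},\qquad w_j:=(u_{y_j,\rho_j}-c_j)/\lambda_j\ \text{ on }F_j,
\]
where $c_j$ is a median on the cap from Lemma~\ref{l:poinc}. After division by $\lambda_j^2\rho_j^{d-2}$, the measure $\mu$ becomes a measure $\mu_j$ with $\mu_j(B_1)=1$ and $\mu_j(B_\tau)>\tau^{\kappa'}$. On $F_j$ it is given by
\[
\mu_j=|\nabla w_j|^2\mathcal L^d+\theta_j(|[w_j]|)\,\HH\llcorner J_{w_j},
\]
where $\theta_j(t)$ is comparable to $M_jt^\alpha$ for $\lambda_jt\le2K$.

Let $L$ be the Lipschitz constant of $\theta$ on $[a/2,\infty)$. Changing the trace of $w_j$ on $\Gamma_j$ by $\varphi$ costs at most $L_j\int_{\Gamma_j}|\varphi|\dd\HH$, with $L_j:=L\rho_j/\lambda_j$, as long as $\lambda_j|\varphi|\le a/4$. Since the claim fails, $\lambda_j^2\ge\tau^{\kappa'}\rho_j^{\kappa'+2-d}$. Hence $L_j\to0$.

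We shall prove that
\begin{equation}\label{goal}
\limsup_{j\to\infty}\mu_j(F_j\cap B_\tau)\le C_d\tau^d .
\end{equation}
The same then holds on the other side, and we reach a contradiction if $2C_d\tau^d<\tau^{\kappa'}$.

\emph{Step 2: Compactness.}
Define
\[
g_j:=\min\{w_j^2,M_j|w_j|^\alpha\},\qquad f_j:=g_j^{1/2}\operatorname{sign}w_j.
\]
Then $f_j=w_j$ on $\{|w_j|\le T_j\}$. Elementary estimates give
\[
|\nabla f_j|\le|\nabla w_j|,\qquad|[f_j]|\le CT_j^{-1}M_j|[w_j]|^\alpha,\qquad|[g_j]|\le CM_j|[w_j]|^\alpha .
\]
By Lemma~\ref{l:poinc}\,(ii), $\int_{F_j\cap B_{1/2}}|f_j|\le C$. The jump part of $Df_j$ tends to $0$. So a subsequence of $f_j$ converges in $L^1_{\rm loc}(H\cap B_{1/2})$ to some $w\in W^{1,2}(H\cap B_{1/2})$ with $\int|\nabla w|^2\le1$. The set $\{|w_j|>T_j\}\cap B_{1/2}$ has vanishing measure. Hence $w_j\to w$ in measure, and $\chi_{F_j}\nabla w_j\rightharpoonup\chi_H\nabla w$ in $L^2(B_{1/2})$.

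Comparing $w_j$ with $w_j+\varphi$ for $\varphi\in C_c^\infty(B_{1/2})$ and using $L_j\to0$, we find $\int_H\nabla w\cdot\nabla\varphi\dd x=0$. So the even extension of $w$, still denoted by $w$, is harmonic in $B_{1/2}$.

Let $\zeta$ be a cut-off function between $B_{1/4}$ and $B_{1/2}$, and put $X_j:=\|\zeta^{d+1}g_j\|_{L^{1^*}(F_j)}$. Since $|\nabla g_j|\le g_j+|\nabla w_j|^2$, Lemma~\ref{l:poinc}\,(i) and H\"older's inequality give
\begin{align*}
X_j+\int_{\Gamma_j}\zeta^{d+1}g_j\dd\HH&\le C+C\int_{F_j}\zeta^dg_j\dd x\\
&\le C+CX_j^{\frac d{d+1}}\Big(\int_{F_j\cap B_{1/2}}|f_j|\dd x\Big)^{\frac2{d+1}} .
\end{align*}
So the left-hand side is bounded. In particular, $g_j$ is equi-integrable on $F_j\cap B_{1/4}$. Let $\bar w_j$ be the truncation of $w_j$ at $\pm T_j$. We conclude that
\begin{equation}\label{strong}
\int_{F_j\cap B_{1/4}}|\bar w_j-w|^2\dd x\to0,\qquad\int_{\{|w_j|>T_j\}\cap B_{1/4}}g_j\dd x\to0,\qquad\int_{\Gamma_j\cap B_{1/4}}g_j\dd\HH\le C .
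\end{equation}

\emph{Step 3: Comparison.}
By \eqref{strong} there are radii $r_j\in(1/8,1/4)$ with
\[
\int_{F_j\cap\partial B_{r_j}}\theta_j(|w_j-\bar w_j|)\dd\HH\to0.
\]
Let $\xi$ be a cut-off function between $B_\tau$ and $B_{2\tau}$. We replace $w_j$ by $v_j:=\xi w+(1-\xi)\bar w_j$ in $F_j\cap B_{r_j}$.

We first check that the cost on $\Gamma_j$ tends to $0$. We have $|v_j-w_j|\le C+|w_j|$. Where $|w_j|\le T_j$, we use $L_j|w_j|\le L_j(1+g_j)$. Elsewhere, the bound $\lambda_j|w_j|\le2\eta_j$ gives $L_j|w_j|\le L(2\eta_j)^{1-\alpha}g_j$. By \eqref{strong} both contributions vanish in the limit.

In $F_j\cap B_{r_j}$, the function $v_j$ has no jumps in $B_\tau$, and its other jumps are no larger than those of $w_j$. The term $(w-\bar w_j)\nabla\xi$ tends to $0$ in $L^2$. By convexity and minimality,
\[
\mu_j(F_j\cap B_{r_j})\le\int_{B_{2\tau}}|\nabla w|^2\dd x+\mu_j(F_j\cap B_{r_j}\setminus B_\tau)+o(1).
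\]
Since $w$ is harmonic, the integral is at most $C_d\tau^d$. This proves \eqref{goal}.
\end{proof}

We decrease $\rho_0$ so that $\rho_0^{\kappa'-\kappa}\le\eps_0$. Then the hypothesis of the lemma passes from $\rho$ to $\tau\rho$. Iteration shows that, in both cases,
\begin{equation}\label{iter}
\mu(B_\rho(y))\le\eps_0\rho^\kappa\quad\Longrightarrow\quad\mu(B_r(y))\le C\eps_0(r/\rho)^{\kappa'}\rho^\kappa\quad\text{for all }r\le\rho .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:power}]
(i) Suppose that $\en(B_\rho(y))\le2^{-\kappa}\eps_0\rho^\kappa$ for some small $\rho$. Then \eqref{iter} applies at every point of $B_{\rho/2}(y)$, with radius $\rho/2$. Since $\kappa'>d-1$, the measure $\en$ does not charge $J_u\cap B_{\rho/2}(y)$. So $u$ belongs to $W^{1,2}$ there and is harmonic. Hence the lower $\kappa$-dimensional density of the finite measure $\en$ is bounded from below on $\overline{J_u}\cap\Omega$. This proves (i).

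(ii) Fix $t>0$, $p\in(0,1)$ and $x_0\in J_u\cap\Cr_t$. Choose $R$ as in Proposition~\ref{p:slab}, so small that $R\le\rho_0$ and $\Cr_t\cap B_R(x_0)\subset\Gamma$. Call $y\in\Gamma\cap B_{R/2}(x_0)$ \emph{bad} if
\[
\mu(B_\rho(y))>2^{-\kappa}\eps_0\rho^\kappa\quad\text{for all small }\rho.
\]
By Proposition~\ref{p:slab}, a disjoint family of such balls of radius $\rho$ has at most $C'\rho^{p-\kappa}$ members. So the bad points form a set of dimension at most $\kappa-p$.

Let $y$ be a point that is not bad. Then \eqref{iter} in case (b) gives $\mu(B_r(z))\le Cr^{\kappa'}$ for all $z\in\Gamma$ near $y$ and all small $r$. If $z\notin\Gamma$ is close enough to $y$, it follows that $\en(B_{\ds(z)}(z))\le C\ds(z)^{\kappa'}$. Since $\kappa'>\kappa$, this is below the threshold in the proof of (i). So $u$ is harmonic near $z$. Therefore $\overline{J_u}=\Gamma$ near $y$, and by H\"older's inequality
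\[
|Du|(B_r(z)\setminus\Gamma)\le Cr^{(d+\kappa)/2}=Cr^{d-1+\beta}
\]
for all $z\in\Gamma$ near $y$ and all small $r$.

By Lemma~\ref{l:dev}, $\dev(z,r)\le Cr^{\alpha\beta}$ uniformly in $z$, and $F$ blows up to a half-space at each such $z$. Tamanini's theorem \cite{Tam} states that under these two conditions $\partial F$ is a hypersurface of class $C^{1,\alpha\beta/2}$. Countably many balls $B_{R/2}(x_0)$ cover $J_u\cap\Cr_t$. Letting $p\to1$ and $t\to0$, we see that the points of $J_u$ near which $\overline{J_u}$ is not such a hypersurface form a set of dimension at most $\kappa-1$.
\end{proof}

\end{document}
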